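\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\sc Proof of #1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cV}{{\cal V}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\ev}{{\rm ev}}

\begin{document}

\title{{\bf Smooth standing waves of the nonlinear variational wave equation}}
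\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We consider the quasilinear, completely resonant equation
$u_{tt}-c(u)(c(u)u_x)_x=0$ on an interval, with Dirichlet boundary conditions.
If $\frac32c'(0)^2<c(0)c''(0)<2c'(0)^2$, we construct near every linear frequency
uncountably many small time-periodic solutions which are real analytic, and so never form cusps.
The condition is sharp: if it fails and $(c'(0),c''(0))\neq(0,0)$, no classical standing waves
bifurcate from the linear ones. For a nematic liquid crystal with unequal elastic constants this
singles out one open interval of anchoring angles. The proof uses characteristic coordinates, in
which the small divisors cause no loss of derivatives, and a bifurcation equation for closed plane curves.
\\[2mm]
Keywords: Variational wave equation, quasilinear wave equations, complete resonance,
periodic solutions, small divisors.
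\\[1mm]
2020 AMS subject classification: 35L72, 35B10, 37K50.

\section{Introduction}

This paper is concerned with free vibrations of the nonlinear variational wave equation
\be\label{main}
\begin{cases} u_{tt}-c(u)\big(c(u)u_x\big)_x=0,\\ u(t,0)=u(t,\pi)=0.\end{cases}
\ee
By a {\it standing wave} we mean a $C^2$ solution which is periodic and even in $t$.
The wave speed is always assumed to satisfy
\begin{itemize}
\item $(C1)$ \ $c$ is real analytic near $0$ and $c(0)>0$,
\end{itemize}
and we rescale time so that $c(0)=1$. The decisive condition will be
\begin{itemize}
\item $(C2)$ \ $\frac32\,c'(0)^2<c(0)c''(0)<2\,c'(0)^2$.
\end{itemize}

Equation (\ref{main}) is a Hamiltonian system with energy
$\frac12\int_0^\pi (u_t^2+c(u)^2u_x^2)\,dx$. It describes planar oscillations of the director of a
nematic liquid crystal \cite{HS}, in which case
\be\label{nematic}
c(u)^2=\kappa_1\cos^2(\vartheta+u)+\kappa_2\sin^2(\vartheta+u).
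\ee
Here $\kappa_1,\kappa_2>0$ are elastic constants and $\vartheta$ is the angle at which the director
is anchored to the walls. The equation is {\it completely resonant}: its linear frequencies are the
positive integers, and all solutions of the linearized problem are $2\pi$-periodic.

Free vibrations of {\it semilinear} wave equations have a long history. Rabinowitz \cite{Ra}
obtained them for rational frequencies by global variational methods, and Craig and Wayne \cite{CW}
treated the small divisors of irrational frequencies by a Nash--Moser scheme. Bambusi \cite{Ba}
observed that for badly approximable frequencies a contraction argument suffices. In the completely
resonant case the bifurcation equation is infinite dimensional. Small periodic solutions were found
for cubic nonlinearities in \cite{LS}, \cite{BP} and for general ones in \cite{BB1}. Sets of
frequencies of positive measure were reached in \cite{GMP}, \cite{BB2}, and solutions of a different
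type have been constructed recently in \cite{FM}.

For {\it quasilinear} wave equations the characteristics may focus, and the classical results are
negative. Lax \cite{La} and Keller and Ting \cite{KT} excluded smooth periodic motions of genuinely
nonlinear strings. Klainerman and Majda \cite{KM} proved that every small nontrivial motion of the
classical nonlinear string, with Dirichlet or Neumann conditions, becomes singular. Apart from
examples with special stress--strain laws \cite{Gr}, the positive results that we know for local
equations rely on dispersion or on an inhomogeneous medium. This is so for standing water waves
\cite{IPT}, for Klein--Gordon equations with second order perturbations \cite{BFPT}, \cite{QKG}, and
for the work \cite{TY} on sound waves over non-resonant entropy profiles.

Equation (\ref{main}) has neither dispersion nor inhomogeneity. On the line, smooth solutions of
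arbitrarily small energy can form cusps in finite time, as shown by Glassey, Hunter and Zheng
\cite{GHZ}; see also \cite{GG}. Apart from rarefactive solutions \cite{ZZ}, its global theory
therefore deals with weak solutions \cite{BZ}, \cite{HR}, and its bounded travelling waves are
weak solutions too \cite{GR}. As far as we know, it has been open whether (\ref{main}) has
nontrivial smooth periodic solutions.

We show that it has, and we determine when they bifurcate from the linear standing waves.
Under $(C2)$, for each $N\geq1$, there are uncountably many real analytic standing waves
$$
u_\e(t,x)=\e\Big(H\big(N(t+x)\big)-H\big(N(t-x)\big)+o(1)\Big),
$$
with minimal periods tending to $2\pi/N$ as $\e\to0$, see Theorem \ref{thm:exist}. If $(C2)$ fails
and $(c'(0),c''(0))\neq(0,0)$, then no sequence of standing waves has an expansion of this kind, in
$C^2$, whatever the nonzero profile, see Theorem \ref{thm:non}. For the speed (\ref{nematic}) with
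$\kappa_1\neq\kappa_2$ the two theorems cover every anchoring angle, see Corollary \ref{cor:nem}.
To our knowledge these are the first small smooth periodic solutions of a homogeneous,
non-dispersive quasilinear wave equation whose speed has nonzero derivative at the equilibrium.

We now describe the proof. We prescribe periodic Cauchy data on the wall $x=0$ and evolve them in
$x$, as in \cite{TY}. We do so in characteristic coordinates, which make the equation semilinear
\cite{BZ}, \cite{HR}. The parametrization of the wall is one of the unknowns, and we require that
one round trip of a characteristic between the walls act on it as a prescribed rotation.
Three points have to be settled.

The first is the loss of derivatives. We choose the rotation number badly approximable, as in
\cite{Ba}, \cite{BP}, \cite{BB1}, so that the small divisors cost exactly one derivative. Unlike in
those papers, the equation offers no smoothing to compensate for this. We find, however, two
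nonlinear differential expressions whose increments along the characteristics are one derivative
smoother than the expressions themselves (Lemma \ref{lem:smooth}). Imposing the boundary condition
on them avoids any Nash--Moser iteration. The device is similar to Herman's use of the Schwarzian
derivative for circle diffeomorphisms \cite{He}.

The second is the bifurcation equation. Reflection at a wall changes the sign of a wave, so the
quadratic steepening cancels over a round trip. As for the even nonlinearities in \cite{BB1}, one
has to go to second order. The outcome (Lemma \ref{lem:aver}) is the equation
$$
z''+\la|z'|\ra\,|z'|\,Mz=0
$$
for a closed plane curve $z$, where $\la\cdot\ra$ is the mean and
\be\label{M}
M={\rm diag}(m_1,m_2),\qquad m_1:=\frac{2c'(0)^2-c''(0)}{8},\qquad m_2:=\frac{c'(0)^2}{16}.
\ee
Condition $(C2)$ says that $0<m_1<m_2$. The wave is smooth when the tangent of $z$ avoids one given
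direction. This rules out simple closed curves, and we look for a figure eight.

The third is non-degeneracy. The figure eight is not explicit, but in arclength it is the
equilibrium of an inextensible chain whose coordinates are first eigenfunctions of two
Sturm--Liouville problems. This yields non-degeneracy in the whole range $0<m_1<m_2$.

The plan is the following. Section 2 contains the functional setting. In section 3 we solve the
bifurcation equation. In section 4 we prove the existence and the non-existence theorems, and in
section 5 the regularity of the solutions. Two computations are postponed to the Appendix.

\section{The functional setting}

Let $\T:=\R/2\pi{\bf Z}$. For a function $f$ on $\T$ we denote by $\la f\ra$ its mean, by
$f^\ev$, $f^\odd$ its even and odd parts, and we set $\tau_hf:=f(\cdot+h)$. Given $\sigma>0$, to be
chosen in section 4, and $\nu\geq0$, we use the complex Banach algebras
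$$
\cA^\nu:=\Big\{f=\sum_{l\in{\bf Z}}f_le^{il\theta}\ \Big|\
\|f\|_\nu:=\sum_l(1+|l|)^\nu e^{\sigma|l|}|f_l|<\infty\Big\}.
$$
Translations are isometries of $\cA^\nu$, and $\|\tau_hf-f\|_\nu\leq|h|\,\|f\|_{\nu+1}$.

Define the analytic function $k$ near $0$ by
$k\big(\int_0^uc^{1/2}\big):=c'(u)/(4c(u)^{3/2})$. By (\ref{M}),
\be\label{k01}
k_0:=k(0),\quad k_1:=k'(0)\qquad\hbox{satisfy}\qquad k_0^2=m_2,\quad k_1-2k_0^2=-2m_1.
\ee
We fix an integer $N\geq1$ and work on the strip $\theta\in\R$, $0\leq y\leq\bar y:=(N+1)\pi$, with
$$
X:=\theta+y,\qquad Y:=\theta-y,\qquad
\partial_\theta=\partial_X+\partial_Y,\qquad\partial_y=\partial_X-\partial_Y.
$$
Setting $K=K(w):=\e k(\e w)$, we consider the semilinear system
\be\label{sys}
\begin{aligned}
A_Y&=-2KABR,\qquad & R_Y&=KB(R^2-S^2),\qquad & w_X&=AR,\\
B_X&=-2KABS, & S_X&=KA(S^2-R^2), & w_Y&=BS,
\end{aligned}
\ee
with the Cauchy data
\be\label{data}
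A=B=e^p,\qquad R=-S=r,\qquad w=0\qquad\hbox{on } y=0.
\ee
The datum $\xi:=(p,r)$ is always {\it even} and $2\pi$-periodic. In the next three lemmas $\cB$ is
either $\cA^2$ or $C^1(\T)$. The smallness of $\e$ and the symbols $O(\cdot)$ are uniform for $\xi$
in bounded sets and $y\in[0,\bar y]$.

\begin{lemma}\label{lem:cauchy}
For $\xi\in\cB^2$ and $|\e|$ small, problem (\ref{sys})-(\ref{data}) has a solution
$(\log A,\log B,R,S,w)\in C([0,\bar y],\cB^5)$. It is uniformly bounded, holomorphic in $(\xi,\e)$,
real for real $(\xi,\e)$, and
\be\label{sym}
B(\theta,y)=A(-\theta,y),\qquad S(\theta,y)=-R(-\theta,y),\qquad w(\theta,y)=w(-\theta,y).
\ee
\end{lemma}

\begin{pf}
Put $w:=\int_0^y(AR-BS)\,dy'$. Integrate the equations for $\log A$, $R$ along the lines
$X={\rm const}$ and those for $\log B$, $S$ along the lines $Y={\rm const}$. Since $K=O(\e)$, we
obtain a fixed point problem for a holomorphic map with Lipschitz constant $O(\e)$ on a ball of
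$C([0,\bar y],\cB^4)$. Its solution satisfies
$$
(AR)_Y=-KAB(R^2+S^2)=(BS)_X,
$$
that is $(AR+BS)_y=(AR-BS)_\theta$. As $AR+BS=0$ on $y=0$, we get $w_\theta=AR+BS$, which gives the
two equations for $w$. The problem is invariant under the exchange (\ref{sym}), so (\ref{sym})
follows from uniqueness.
\end{pf}

For real $\xi$ and $\e$ we define $u$, $t$, $x$ on the strip by $\int_0^uc^{1/2}=\e w$, by $t=x=0$
at the origin, and by
\be\label{tx}
dt=c(u)^{-1/2}(A\,dX+B\,dY),\qquad dx=c(u)^{1/2}(A\,dX-B\,dY).
\ee

\begin{lemma}\label{lem:phys}
The forms (\ref{tx}) are closed. If $0<L<\min x(\cdot,\bar y)$, then $(\theta,y)\mapsto(t,x)$ is a
$C^2$ diffeomorphism from $\{x\leq L\}$ onto $\R\times[0,L]$. As a function of $(t,x)$, $u$ is a
$C^2$ solution of $u_{tt}=c(u)(c(u)u_x)_x$, even and $4\pi\la e^p\ra$-periodic in $t$. At the
boundary point $(t,x)=(2\int_0^\theta e^p,0)$ one has $u=0$ and $u_x=\e r(\theta)$.
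\end{lemma}

\begin{pf}
Since $d\log c/dw=4K$, system (\ref{sys}) gives
\begin{align*}
(c^{-1/2}A)_Y&=-2Kc^{-1/2}AB(R+S)=(c^{-1/2}B)_X,\\
(c^{1/2}A)_Y&=2Kc^{1/2}AB(S-R)=-(c^{1/2}B)_X,
\end{align*}
so the forms are closed. We have
\be\label{xder}
x_\theta=c^{1/2}(A-B),\qquad x_y=c^{1/2}(A+B)>0,\qquad t_\theta x_y-t_yx_\theta=4AB>0.
\ee
Also $x=0$ on $y=0$, $x$ is periodic in $\theta$, and
$t(\theta+2\pi,y)=t(\theta,y)+4\pi\la e^p\ra$. Hence each level set of $x$ in $\{x\leq L\}$ is a
periodic graph over $\theta$, along which $t$ increases from $-\infty$ to $+\infty$. This gives the
diffeomorphism. By (\ref{sym}), $t$ is odd in $\theta$, while $x$ and $u$ are even.

By (\ref{tx}), $\partial_X=c^{-1/2}A(\partial_t+c\partial_x)$ and
$\partial_Y=c^{-1/2}B(\partial_t-c\partial_x)$. Thus $u_t+cu_x=\e R$ and $u_t-cu_x=\e S$. The
equation for $R$ becomes $(\partial_t-c\partial_x)(u_t+cu_x)=c'(u)u_tu_x$, which is the wave equation.
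\end{pf}

To follow a function along the lines $X={\rm const}$ we write
$$
\hat f(y):=\tau_{-y}f(\cdot,y),\qquad \hat\xi(y):=\big(\log\hat A(y),\hat R(y)\big),
$$
so that $\hat f(y)$ is a function of $X$ and $\partial_y\hat f=-2\widehat{f_Y}$. Let $I$, $\eta$, $J$
be the odd primitives of $e^p$, $e^pr$, $e^pr^2$. For two such primitives the function
$\{f,g\}:=\la g'\ra f-\la f'\ra g$ is odd and periodic. We define $V=(V_1,V_2)$ by
\be\label{V}
\begin{aligned}
V_1(\xi)&:=\frac{m_2}2\{J,I\}-m_1r\{\eta,I\},\\
V_2(\xi)&:=-\frac{m_2}2r\{J,I\}+\frac{m_1}2\big(r^2\{\eta,I\}-\{\eta,J\}\big).
\end{aligned}
\ee

\begin{lemma}\label{lem:aver}
In the norm of $\cB$ we have $\hat\xi(y)=\xi+O(\e)$, $\partial_y\hat\xi=O(\e)$,
$w=\eta(X)-\eta(Y)+O(\e)$, and
\be\label{aver}
\hat\xi(N\pi)^\odd=8N\pi\e^2V(\xi)+O(\e^3).
\ee
\end{lemma}

We next introduce the quantities on which the boundary condition will be imposed. Set
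$$
E^\nu:=\cA^{\nu+1}\times\cA^{\nu+2},\qquad F^\nu:=\cA^{\nu+1}\times\cA^\nu,\qquad
Z(p,r):=\big(p,\ e^{2p}(e^{-p}r')'-r\big).
$$
The map $Z:E^\nu\to F^\nu$ is holomorphic and bounded on bounded sets. It commutes with translations
and with $\theta\mapsto-\theta$. Multiplying by $e^{-2p}\bar f$ and integrating, we see that for real $p$
\be\label{inj}
e^{2p}(e^{-p}f')'-f=0\quad\hbox{on }\T\qquad\Longrightarrow\qquad f=0.
\ee
For the solution of Lemma \ref{lem:cauchy} with $\cB=\cA^2$ we define
$$
\rho:=R_X/A,\qquad \zeta:=\big(\log A,\ A^2\rho_\theta-R\big).
$$
Since $R_X=R_\theta-R_Y$ and, by (\ref{sym}), $R^2-S^2=4R^\ev R^\odd$, on every line $y={\rm const}$
\be\label{zetaZ}
\zeta=Z(\log A,R)-\Big(0,\ 4A^2\big(KBA^{-1}R^\ev R^\odd\big)_\theta\Big).
\ee
In particular $\zeta(\cdot,0)=Z(\xi)$. For $\xi\in E^1$ this function lies only in $F^1$, but its
increment is more regular.

\begin{lemma}\label{lem:smooth}
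For $\xi$ in a bounded subset of $E^1$ we have $\|\hat\zeta(y)-Z(\xi)\|_{F^2}=O(\e)$.
\end{lemma}

Lemmas \ref{lem:aver} and \ref{lem:smooth} are proved in the Appendix.

\begin{lemma}\label{lem:bc}
Let $\xi\in E^1$ and $\e$ be real, and let $0<\ell<\bar y$. If $\zeta(\cdot,\ell)$ is even and
$\la w(\cdot,\ell)\ra=0$, then $u=0$ and $x$ is constant on the line $y=\ell$.
\end{lemma}

\begin{pf}
On this line $A$ is even, so $B=A$ by (\ref{sym}). As $K$ is even too, the last term of
(\ref{zetaZ}) is even. Hence $A^2(A^{-1}R_\theta)_\theta-R$ is even, and (\ref{inj}) gives
$R^\odd=0$, that is $S=-R$. Therefore $w_\theta=AR+BS=0$ and $x_\theta=c^{1/2}(A-B)=0$.
\end{pf}

The wave equation is invariant under the dilations of $(t,x)$. So any $\xi$ as in
Lemma \ref{lem:bc} produces a standing wave of (\ref{main}).

\section{The bifurcation equation}

As $\e\to0$ our problem will reduce to the system
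\be\label{bif}
\xi'=V(\xi),\qquad\la e^pr\ra=0,\qquad\la e^p(r^2-1)\ra=0
\ee
for a real even $\xi$. The map
$$
\Psi(p,r):=e^p\Big(r,\frac{r^2-1}2\Big)
$$
is an analytic diffeomorphism of $\R^2$ onto the complement of the half-line
$\{0\}\times[0,\infty)$. Indeed, in complex notation, $\Psi=-\frac i2e^p(1+ir)^2$. Put
$q:=(J-I)/2$ and $z:=(\eta,q)$. Then $z$ is odd, $z'=\Psi(\xi)$, $|z'|=e^p(1+r^2)/2$, and the two
scalar conditions in (\ref{bif}) say that $z$ is periodic. When they hold, we have
$\la I'\ra=\la J'\ra=\la|z'|\ra=:\lambda$, and (\ref{V}) becomes
$$
V(\xi)=\lambda\Big(m_2q-m_1r\eta,\ -m_2rq+\frac{m_1}2(r^2-1)\eta\Big).
$$
It follows that
\be\label{DPsiV}
D\Psi(\xi)V(\xi)=V_1\Psi(\xi)+V_2\,e^p(1,r)=-\lambda|z'|Mz.
\ee
Thus (\ref{bif}) is equivalent to
\be\label{curve}
z''+\la|z'|\ra\,|z'|\,Mz=0
\ee
for odd $2\pi$-periodic curves whose velocity avoids $\{0\}\times[0,\infty)$. Moreover the left
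side of (\ref{curve}) equals $D\Psi(\xi)(\xi'-V(\xi))$, so the linearized problems at a solution
are equivalent as well.

\begin{proposition}\label{prop}
Let $0<m_1<m_2$. Equation (\ref{curve}) has an odd, $2\pi$-periodic, real analytic solution
$z_*=(\eta_*,q_*)$ such that
\begin{itemize}
\item[i)] $\eta_*'$ has exactly two zeros in $\T$, both simple, and $q_*'<0$ at these points;
\item[ii)] the linearization of (\ref{curve}) at $z_*$ has no nonzero smooth, odd, $2\pi$-periodic
solution.
\end{itemize}
\end{proposition}

The rest of the section contains the proof. We write $\Sigma:={\rm diag}(1,-1)$.

\begin{lemma}\label{lem:shoot}
Equation (\ref{curve}) has an odd, $2\pi$-periodic, analytic solution $z_*$ satisfying i), such that
$z_*(\pi-\theta)=\Sigma z_*(\theta)$ and $\eta_*'>0$, $q_*>0$ on $(0,\pi/2)$.
\end{lemma}

\begin{pf}
For $\phi\in[0,\pi/2]$ consider the Cauchy problem
\be\label{ivp}
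z''=-|z'|Mz,\qquad z(0)=0,\qquad z'(0)=(\cos\phi,\sin\phi).
\ee
The vector field is locally Lipschitz and the points with $z'=0$ are equilibria, so $n:=|z'|$ never
vanishes. From $n'=-Mz\cdot z'$ we get $n=1-\frac12Mz\cdot z$. Hence $z$ is global, analytic, and
bounded uniformly in $\phi$. We can write $z=(\eta,q)=(f\cos\phi,g\sin\phi)$, where
$$
f''=-m_1nf,\qquad g''=-m_2ng,\qquad f(0)=g(0)=0,\qquad f'(0)=g'(0)=1.
$$
The functions $f,g$ depend continuously on $\phi\in[0,\pi/2]$. Let
$\theta_1,\theta_2\in(0,\infty]$ be the first positive zeros of $f'$ and of $g$ respectively. On
$(0,\min(\theta_1,\theta_2))$ the function $W:=f'g-fg'$ is positive and increasing, since
$W'=(m_2-m_1)nfg$.

{\it If $\phi<\pi/2$, then $\min(\theta_1,\theta_2)<\infty$.} Otherwise $g$ is positive and concave
on $(0,\infty)$, so $g'\geq0$ and $g(\theta)\leq\theta$. Then $f'\geq W/g\geq W(1)/\theta$ for
$\theta\geq1$, which contradicts the boundedness of $\eta$.

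{\it If $\phi=0$, then $\theta_2<\theta_1$.} Indeed in this case $f'=n>0$, so $\theta_1=\infty$.

{\it If $\phi<\pi/2$ is close to $\pi/2$, then $\theta_1<\theta_2$.} Suppose instead that
$\theta_2\leq\theta_1$ along a sequence $\phi\uparrow\pi/2$. Then $\theta_2$ is finite. Let
$\theta_0$ be the maximum point of $g$ in $[0,\theta_2]$. For $\phi=\pi/2$ we have $g'=n>0$
everywhere, so $\theta_0\to\infty$. The limit of $f$ is nondecreasing on $[0,1]$, hence positive on
$(0,1]$, and so $W(1)$ stays bounded away from zero. As $g$ is bounded, $f'\geq W(1)/g$ is bounded
below on $[1,\theta_0]$ by a positive constant. Thus $f(\theta_0)\to\infty$. On the other hand, since
$n\geq|q'|$,
$$
1\geq f'(\theta_0)-f'(\theta_2)=m_1\int_{\theta_0}^{\theta_2}nf\geq m_1f(\theta_0)q(\theta_0)
\geq m_1f(\theta_0)q(1).
$$
The right side tends to infinity, a contradiction.

The smaller of $\theta_1,\theta_2$ is a simple zero. Hence $\{\theta_1<\theta_2\}$ and
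$\{\theta_2<\theta_1\}$ are disjoint, nonempty, open subsets of $[0,\pi/2)$. By connectedness there
is $\phi\in(0,\pi/2)$ with $\theta_1=\theta_2=:\theta_*<\infty$. By uniqueness in (\ref{ivp}), the
corresponding $z$ is odd and $z(2\theta_*-\theta)=\Sigma z(\theta)$. So $z$ has period $4\theta_*$
and $q$ has period $2\theta_*$. The zeros of $\eta'$ are the odd multiples of $\theta_*$. They are
simple, and $q'<0$ there.

Finally $z_*(\theta):=az(b\theta)$ solves $z_*''=-(b/a)|z_*'|Mz_*$. We take $b:=2\theta_*/\pi$ and
choose $a>0$ so that $b/a=\la|z_*'|\ra$.
\end{pf}

To prove ii) we pass to arclength. Given a smooth odd periodic curve $z$ with $z'\neq0$, set
$$
\lambda:=\la|z'|\ra,\qquad s:=\frac1\lambda\int_0^\theta|z'|,\qquad
\Gamma(s):=\frac{z(\theta)}\lambda,\qquad n(s):=\frac{|z'(\theta)|}{\lambda^3}.
$$
Then $\Gamma$ is odd, $n$ is even, and both are $2\pi$-periodic. One recovers $z$ from $(\Gamma,n)$
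through $\lambda^2=\la1/n\ra$ and $d\theta=ds/(\lambda^2n)$. The left side of (\ref{curve}) equals
$\lambda^2|z'|\big((n\Gamma')'+M\Gamma\big)$, so (\ref{curve}) becomes
\be\label{chain}
(n\Gamma')'+M\Gamma=0,\qquad|\Gamma'|=1.
\ee
Apply this change of variables to $z_*+a\dot z$, where $\dot z$ solves the linearized equation, and
differentiate at $a=0$. We obtain smooth periodic functions $h$ (odd) and $\mu$ (even) with
\be\label{lin}
P'+Mh=0,\qquad P:=nh'+\mu\Gamma',\qquad\Gamma'\cdot h'=0.
\ee
By the inversion formulas, $\dot z=0$ if $h=0$ and $\mu=0$. So ii) follows from the next lemma.

\begin{lemma}
Let $(\Gamma,n)$ correspond to $z_*$. Then (\ref{lin}) implies $h=0$ and $\mu=0$.
\end{lemma}

\begin{pf}
Write $L:=\pi/2$. We have $\Gamma(\pi-s)=\Sigma\Gamma(s)$ and $n(\pi-s)=n(s)>0$. Moreover
$$
\Gamma_1>0\hbox{ on }(0,L],\quad\Gamma_2>0\hbox{ on }(0,L),\quad
\Gamma_2(L)=0,\quad\Gamma'(L)=(0,-1),\quad n'(L)=0.
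$$
Introduce the spaces
$$
\cV:=\{h\in C^1([0,L],\R^2)\ |\ h(0)=0,\ \Gamma'\cdot h'=0\},\qquad\cV_i:=\{h\in\cV\ |\ h_i(L)=0\},
$$
and the form $\cQ(h,\tilde h):=\int_0^L(nh'\cdot\tilde h'-Mh\cdot\tilde h)$, with
$\cQ(h):=\cQ(h,h)$.

{\it The form $\cQ$ is positive definite on $\cV_2$.} Indeed, by (\ref{chain}) and Picone's identity,
$$
\cQ(h)=\sum_{i=1,2}\int_0^Ln\Gamma_i^2\big((h_i/\Gamma_i)'\big)^2\qquad\forall h\in\cV_2.
$$
The boundary terms $n\Gamma_i'h_i^2/\Gamma_i$ vanish, because the zeros of $\Gamma_i$ are simple and
$\Gamma_1'(L)=0$. If $\cQ(h)=0$, then $h_i=a_i\Gamma_i$ with constants $a_i$, and
$a_1\Gamma_1'^2+a_2\Gamma_2'^2\equiv0$. Evaluating at $L$ gives $a_2=0$, and then $a_1=0$.

{\it There is $h^*\in\cV_1\setminus\cV_2$ with $\cQ(h^*)<0$.} Take
$$
h^*:=(0,\Gamma_2)+\chi\Gamma',\qquad\chi(s):=-\int_0^s\Gamma_2'^2.
$$
Then $\Gamma'\cdot(h^*)'=0$ and $h^*(L)=(0,-\chi(L))\neq0$. Equation (\ref{chain}) implies
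$$
n''=n|\Gamma''|^2-M\Gamma'\cdot\Gamma',\qquad
n'\Gamma_2'^2=-\big(n\Gamma_2'^2+m_2\Gamma_2^2\big)'.
$$
Integrating by parts we find $\cQ((0,\Gamma_2))=0$, $\cQ((0,\Gamma_2),\chi\Gamma')=n(L)\chi(L)$ and
\begin{align*}
\cQ(\chi\Gamma')&=\int_0^L\big(n\chi'^2+n''\chi^2\big)
=\int_0^L\big(n\Gamma_2'^4+2\chi n'\Gamma_2'^2\big)\\
&=-2n(L)\chi(L)-\int_0^L\Gamma_2'^2\big(n\Gamma_2'^2+2m_2\Gamma_2^2\big).
\end{align*}
Hence $\cQ(h^*)=-\int_0^L\Gamma_2'^2(n\Gamma_2'^2+2m_2\Gamma_2^2)<0$.

Now let $(h,\mu)$ solve (\ref{lin}). The involution
$(h,\mu)(s)\mapsto(\Sigma h(\pi-s),\mu(\pi-s))$ preserves the space of solutions and sends $P$ to
$-\Sigma P(\pi-s)$. So we may assume that $(h,\mu)$ is an eigenvector of it. By (\ref{lin}),
$$
\cQ(h,\tilde h)=P(L)\cdot\tilde h(L)\qquad\forall\tilde h\in\cV.
$$
If the eigenvalue is $1$, then $h_2(L)=P_1(L)=0$. Thus $h\in\cV_2$ and $\cQ(h)=0$, so $h=0$ on
$[0,L]$. If the eigenvalue is $-1$, then $h_1(L)=P_2(L)=0$. Thus $h\in\cV_1$ is $\cQ$-orthogonal to
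$\cV_1$. Choosing $a$ with $h-ah^*\in\cV_2$, we get $0\leq\cQ(h-ah^*)=a^2\cQ(h^*)$. Hence $a=0$, and
again $h=0$ on $[0,L]$.

By symmetry $h\equiv0$. Then $\mu\Gamma'$ is constant. Each component of $\Gamma'$ has a zero, so
$\mu=0$.
\end{pf}

\section{Applications to the variational wave equation}

\subsection{Case I: $(C2)$ holds}

By Proposition \ref{prop}-i), the function $\xi_*=(p_*,r_*):=\Psi^{-1}(z_*')$ is a real analytic even
solution of (\ref{bif}). We fix $\sigma>0$ so small that $\xi_*\in E^1$. We denote by ${\cal U}$ the
unit ball centered at $\xi_*$ in the even subspace of the complex space $E^1$.

For $0<\gamma\leq1/4$ consider the set, of the kind introduced in \cite{BP},
$$
{\cal D}_\gamma:=\Big\{\omega>0\ \Big|\ |\omega l-j|\geq\frac\gamma l\quad
\hbox{for all integers }l,j\geq1\Big\}.
$$
It contains every continued fraction $[0;a_1,a_2,\ldots]$ with $a_1$ arbitrary and $a_i\in\{1,2\}$
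for $i\geq2$. Indeed, if $l|\omega l-j|<1/2$, then $j/l$ is a convergent $p_i/q_i$ with $i\geq1$, and
$q_i|\omega q_i-p_i|>1/(a_{i+1}+2)$. So ${\cal D}_\gamma$ is uncountable in every neighborhood of $0$.
We take $\e>0$ small with $8N\e^2\in{\cal D}_\gamma$, and we set
$$
\delta:=-8N\pi\e^2,\qquad\ell:=N\pi+\delta.
$$
Then
\be\label{sd}
|\sin l\delta|\geq\frac{2\gamma}l\qquad\hbox{whenever }l|\delta|>\frac\pi2.
\ee

We have $\zeta(\cdot,\ell)=\tau_{N\pi}\tau_\delta\hat\zeta(\ell)$, and $\tau_{N\pi}$ preserves parity.
Hence $\zeta(\cdot,\ell)$ is even if and only if
\be\label{eqL}
L_\delta Z(\xi)+g=0,\qquad g:=\Big(\tau_\delta\big(\hat\zeta(\ell)-Z(\xi)\big)\Big)^\odd,
\ee
where $L_\delta f:=(\tau_\delta f)^\odd$. Thus $L_\delta\cos l\theta=-\sin(l\delta)\sin l\theta$. Let
$L_\delta^{-1}$ and $\partial^{-1}$ be the inverses of $L_\delta$ and $d/d\theta$, acting from odd
functions to even functions of zero mean. Let $\Pi f:=f-\la f\ra$ and
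$G(\xi):=DZ(\xi)V(\xi)$. We define
\begin{align*}
\Phi_\e(\xi)&:=\Big(\Pi Z(\xi)+L_\delta^{-1}g,\ \ \frac{\la w(\cdot,\ell)\ra}{2\ell},\ \
\la e^p(r^2-1)\ra\Big),\\
\Phi_0(\xi)&:=\Big(\Pi Z(\xi)-\partial^{-1}G(\xi),\ \ \la e^pr\ra,\ \ \la e^p(r^2-1)\ra\Big).
\end{align*}
The target space is $F^1_0\times{\bf C}^2$, where $F_0^1$ consists of the even elements of $F^1$ with
zero mean. A real zero of $\Phi_\e$ satisfies the hypotheses of Lemma \ref{lem:bc}. Note that $V$ maps
even elements of $E^1$ to odd elements of $E^1$, so $G:{\cal U}\to F^1$ is bounded and holomorphic,
with odd values.

\begin{lemma}\label{lem:appr}
The map $\Phi_\e$ is holomorphic on ${\cal U}$, and $\sup_{\cal U}\|\Phi_\e-\Phi_0\|\leq C\e/\gamma$,
where $C$ depends only on $c$ and $N$.
\end{lemma}

\begin{pf}
The estimate of the second component follows from $w=\eta(X)-\eta(Y)+O(\e)$. For the first one we
claim that
\be\label{gest}
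\|g\|_{F^2}=O(\e),\qquad\|g+\delta G(\xi)\|_{F^0}=O(\e^3).
\ee
The first bound is Lemma \ref{lem:smooth}. The same lemma shows that omitting $\tau_\delta$ in the
definition of $g$ causes an error $O(\e|\delta|)$ in $F^1$. So $g=\hat\zeta(\ell)^\odd+O(\e^3)$ in
$F^0$. By Lemma \ref{lem:aver}, in $\cA^2\times\cA^2\subset E^0$,
$$
\hat\xi(\ell)^\ev=\xi+O(\e),\qquad\hat\xi(\ell)^\odd=-\delta V(\xi)+O(\e^3).
$$
In particular $R(\cdot,\ell)^\odd=\tau_{N\pi}(\tau_\delta\hat R(\ell))^\odd=O(\e^2)$ in $\cA^1$. Since
$K=O(\e)$, the last term of (\ref{zetaZ}) is $O(\e^3)$ in $F^0$. Hence
$\hat\zeta(\ell)=Z(\hat\xi(\ell))+O(\e^3)$ in $F^0$. Expanding $Z:E^0\to F^0$ at the even point
$\hat\xi(\ell)^\ev$, we get
$$
Z(\hat\xi(\ell))^\odd=DZ\big(\hat\xi(\ell)^\ev\big)\hat\xi(\ell)^\odd+O(\e^4)=-\delta G(\xi)+O(\e^3).
$$
This proves (\ref{gest}).

We now estimate $L_\delta^{-1}g+\partial^{-1}G$ in $F^1$, splitting the Fourier modes in two groups.
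On the modes $l|\delta|>\pi/2$, by (\ref{sd}), the norm of $L_\delta^{-1}g$ is at most
$\|g\|_{F^2}/2\gamma$, and that of $\partial^{-1}G$ is at most $|\delta|\,\|G\|_{F^1}$. On the modes
$l|\delta|\leq\pi/2$ we write
$$
L_\delta^{-1}g+\partial^{-1}G=L_\delta^{-1}(g+\delta G)+(\partial^{-1}-\delta L_\delta^{-1})G
$$
and use the inequalities
$$
|\sin l\delta|\geq\frac2\pi\,l|\delta|,\qquad
\Big|\frac\delta{\sin l\delta}-\frac1l\Big|\leq|\delta|.
$$
The norm of this part is at most
$\pi|\delta|^{-1}\|g+\delta G\|_{F^0}+|\delta|\,\|G\|_{F^1}=O(\e)$. The estimate follows.

Finally $\Phi_\e$ is bounded, and its scalar components and Fourier coefficients are holomorphic by
Lemma \ref{lem:cauchy}. So it is holomorphic.
\end{pf}

\begin{lemma}\label{lem:iso}
$\Phi_0(\xi_*)=0$ and $D\Phi_0(\xi_*)$ is an isomorphism.
\end{lemma}

\begin{pf}
Since $Z$ commutes with translations, $Z(\xi)'=DZ(\xi)\xi'$. So the first component of $\Phi_0$ is
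$\partial^{-1}DZ(\xi)[\xi'-V(\xi)]$, and $\Phi_0(\xi_*)=0$. The operator $DZ(\xi_*)$ is triangular.
Its diagonal entries are the identity and $f\mapsto e^{2p_*}(e^{-p_*}f')'-f$, so it is injective by
(\ref{inj}). Hence the real and imaginary parts of an element of the kernel of $D\Phi_0(\xi_*)$
solve the linearization of (\ref{bif}). They vanish by Proposition \ref{prop}-ii).

The second diagonal entry is a compact perturbation of the isomorphism
$f\mapsto e^{p_*}(f''-f)$ from $\cA^3$ to $\cA^1$. So $DZ(\xi_*)$ is Fredholm of index zero between
the even subspaces of $E^1$ and $F^1$. Replacing the two means by two other scalar functionals does
not change the index. The operator $\partial^{-1}DG(\xi_*)$ is bounded into $F^2$, hence compact into
$F^1$. Therefore $D\Phi_0(\xi_*)$ is injective and has index zero.
\end{pf}

We can now state and prove our main result.

\begin{theorem}\label{thm:exist}
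Assume $(C1)$ and $(C2)$, with $c(0)=1$. There are an odd, real analytic, $2\pi$-periodic function
$H\not\equiv0$ and, for each $N\geq1$, a constant $\e_N>0$ with the following property. If
$0<\gamma\leq1/4$ and
$$
0<\e\leq\e_N\gamma,\qquad8N\e^2\in{\cal D}_\gamma,
$$
then (\ref{main}) has a standing wave $u_\e$ which is real analytic on $\R\times[0,\pi]$. As
$\e\to0$ with $\gamma$ fixed, its minimal period $T_\e$ tends to $2\pi/N$, and
$$
\e^{-1}u_\e\to H\big(N(t+x)\big)-H\big(N(t-x)\big)
$$
with all derivatives, uniformly on compact sets. Different values of $\e$ give solutions which are
not time translates of each other.
\end{theorem}

\begin{pf}
By Lemma \ref{lem:appr} and the Cauchy estimates, $D\Phi_\e-D\Phi_0=O(\e/\gamma)$ on the ball of
radius $1/2$ about $\xi_*$. The maps $\Phi_\e$, $\Phi_0$ send real functions to real functions. By
Lemma \ref{lem:iso}, if $\e/\gamma$ is small, then $\xi\mapsto\xi-D\Phi_0(\xi_*)^{-1}\Phi_\e(\xi)$ is
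a contraction of a small real ball about $\xi_*$ into itself. We obtain a real zero
$$
\xi_\e=(p_\e,r_\e)=\xi_*+O(\e/\gamma)
$$
of $\Phi_\e$. By Lemmas \ref{lem:phys} and \ref{lem:bc} it defines a solution on
$\R\times[0,L_\e]$, $L_\e:=x(\cdot,\ell)$, which vanishes on both walls. Dilating $(t,x)$ by the factor
$\pi/L_\e$, we get a standing wave $u_\e$ of (\ref{main}) with period
$T_\e:=4\pi^2\la e^{p_\e}\ra/L_\e$.

By Proposition \ref{prop}-i), $r_*$ has exactly two zeros in $\T$, both simple. The same is then true
of $r_\e$. So $\partial_xu_\e(\cdot,0)$ changes sign exactly twice per period, and $T_\e$ is minimal.

A characteristic leaving the wall $y=0$ at $\theta$ returns to it, after one reflection, at
$\theta+2\ell$. Hence the asymptotic mean duration of a round trip, divided by $T_\e$, equals
$\ell/\pi=N(1-8\e^2)$. This number is invariant under time translations, which proves the last
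assertion. Analyticity and the limit $\e\to0$ are treated in section \ref{sec:reg}.
\end{pf}

\subsection{Case II: $(C2)$ fails}

We first show that (\ref{chain}) has no suitable solution outside the range $0<m_1<m_2$, even if $n$
is allowed to vanish or to change sign.

\begin{lemma}\label{lem:sturm}
Let $M\neq0$ and $m_2\geq0$. Let $\Gamma\in C^2(\T,\R^2)$ be odd and $n\in C^1(\T,\R)$. If
(\ref{chain}) holds and $\Gamma'\neq(0,1)$ everywhere, then $0<m_1<m_2$.
\end{lemma}

\begin{pf}
The function $P:=n\Gamma'$ satisfies $P'=-M\Gamma$ and $P''=-M\Gamma'$. Since $\Gamma$ is periodic
with unit speed, the open set $\Omega:=\{\Gamma_2'>0\}$ is not empty. On $\Omega$ we have
$\Gamma_1'\neq0$. If $n$ vanished on all of $\Omega$, we would get $M\Gamma'=0$ there, hence $M=0$.
So there is $s_0\in\Omega$ with $n(s_0)\neq0$.

Let $\Lambda_i$ be the component of $\{P_i\neq0\}\subset\R$ containing $s_0$. It is a bounded
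interval, because $\Gamma_i'$ has zeros. On it $n$ and $\Gamma_i'$ have constant sign, and
$$
0<\int_{\Lambda_i}P_i'^2=m_i\int_{\Lambda_i}n\Gamma_i'^2.
$$
Thus $m_in(s_0)>0$ for $i=1,2$. As $m_2\geq0$, we get $n(s_0)>0$ and $m_1,m_2>0$.

On $\Lambda_2=(s_1,s_2)$ we have $n>0$, $\Gamma_2'>0$ and $\Gamma_1'\neq0$. Changing the sign of
$\Gamma_1$ if necessary, we may assume $\Gamma_1'>0$ there. The function $W:=P_1P_2'-P_1'P_2$
satisfies
$$
W'=(m_1-m_2)\,n\Gamma_1'\Gamma_2',\qquad W(s_2)\leq0\leq W(s_1).
$$
Hence $m_1\leq m_2$.

If $m_1=m_2$, then $W$ is constant, and it is zero because $P'(0)=0$. This means
$n(\Gamma_1\Gamma_2'-\Gamma_1'\Gamma_2)\equiv0$. The function $n$ cannot vanish on an interval, since
$\Gamma$ would vanish there. So $\Gamma$ is everywhere parallel to $\Gamma'$. This is impossible at a
maximum point of $|\Gamma|$.
\end{pf}

\begin{theorem}\label{thm:non}
Assume $(C1)$, with $c(0)=1$, and $(c'(0),c''(0))\neq(0,0)$. Suppose that $(C2)$ does not hold. Let
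$u_j$ be standing waves of (\ref{main}) with periods $T_j\to2\pi/N$, for some $N\geq1$, and let
$0<\e_j\to0$. If $u_j/\e_j\to v$ in $C^2_{\rm loc}(\R\times[0,\pi])$, then $v=0$.
\end{theorem}

\begin{pf}
Suppose that $v\neq0$. Since $NT_j$ is also a period, we may take $N=1$. After a dilation, $u_j$ has
period $4\pi$ and is defined for $0\leq x\leq L_j$, with $L_j\to2\pi$. The even functions
$r_j(\theta):=\e_j^{-1}\partial_xu_j(2\theta,0)$ converge in $C^1(\T)$ to some $r$. The limit $v$ is a
nonzero periodic solution of the linear wave equation with Dirichlet conditions. By d'Alembert's
formula, $r\neq0$ and $\la r\ra=0$. Multiplying all the $\e_j$ by a constant, we may assume
$\la r^2\ra=1$. Then $\xi:=(0,r)$ satisfies the two scalar conditions in (\ref{bif}), with
$\lambda=1$. We write $V$ for $V(\xi)$.

Solve (\ref{sys})-(\ref{data}) in $\cB=C^1(\T)$ with $\e=\e_j$ and datum $(0,r_j)$. Uniformly on the
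strip,
\be\label{xw}
x_y=2+o(1),\qquad w_y=r(\theta+y)+r(\theta-y)+o(1).
\ee
Lemma \ref{lem:phys} gives a $C^2$ solution on $\R\times[0,L_j]$ with the same period as $u_j$ and
the same Cauchy data on $x=0$. By the standard energy estimate, with $x$ as evolution variable, it
coincides with $u_j$. Hence $w=0$ on the curve $\{x=L_j\}$. This curve is a graph
$y=\ell_j(\theta)$, and $\ell_j\to\pi$ uniformly.

On the line $y=\pi$, with coordinate $X=\theta+\pi$, put $D_j:=x-L_j$ and $W_j:=w$. Integrating
(\ref{xw}) between $\ell_j(\theta)$ and $\pi$, we find
\be\label{WD}
W_j=(r+o(1))D_j.
\ee
By (\ref{sym}) and (\ref{xder}), $x_\theta=2c^{1/2}A^\odd$ and $w_\theta=2(AR)^\odd$. So
(\ref{aver}) gives, uniformly,
\be\label{WDder}
D_j'=16\pi\e_j^2\big(V_1+o(1)\big),\qquad W_j'=16\pi\e_j^2\big(rV_1+V_2+o(1)\big).
\ee
In particular the oscillations of $D_j$ and $W_j$ are $O(\e_j^2)$. Using (\ref{WD}) at a zero of $r$,
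we get $\sup|W_j|\leq o(1)\sup|D_j|+O(\e_j^2)$. Using it at a point where $r\neq0$, we get
$\sup|D_j|\leq C\sup|W_j|+O(\e_j^2)$. Therefore $D_j=O(\e_j^2)$.

Along a subsequence, $D_j/(16\pi\e_j^2)$ converges in $C^1(\T)$ to some function $d$. By (\ref{WD})
and (\ref{WDder}), $d'=V_1$ and $(rd)'=rV_1+V_2$, so $d\,r'=V_2$. Let $z$ be the odd periodic curve
with $z'=\Psi(0,r)$. By (\ref{DPsiV}),
$$
(d\,z')'=V_1z'+V_2(1,r)=-|z'|Mz.
$$
In the arclength variable $s=\int_0^X|z'|$, the functions $\Gamma:=z$ and $n:=d\,|z'|$ satisfy the
hypotheses of Lemma \ref{lem:sturm}. Indeed $M\neq0$, because $(c'(0),c''(0))\neq(0,0)$. We conclude
that $0<m_1<m_2$, which is $(C2)$. This is a contradiction.
\end{pf}

\subsection{Nematic liquid crystals}

\begin{corollary}\label{cor:nem}
Let $c$ be given by (\ref{nematic}), with $\kappa_1\neq\kappa_2$ and $\vartheta\in[0,\pi/2]$. The
angles $\vartheta\in(0,\pi/2)$ for which
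\be\label{window}
\frac12<\frac{\kappa_1}{c(0)^2-\kappa_1}+\frac{\kappa_2}{c(0)^2-\kappa_2}<1
\ee
form a nonempty open interval. For these angles the conclusion of Theorem \ref{thm:exist} holds
(after normalizing $c(0)=1$). For all other angles the conclusion of Theorem \ref{thm:non} holds.
\end{corollary}

\begin{pf}
For $\vartheta=0$ and $\vartheta=\pi/2$ we have $c'(0)=0$ and $c''(0)\neq0$, so $(C2)$ fails.
Otherwise $c'(0)\neq0$. The function $C:=c^2$ satisfies $C'^2=4(C-\kappa_1)(\kappa_2-C)$ and
$C''=2(\kappa_1+\kappa_2-2C)$. Hence
$$
\frac{cc''}{c'^2}=\frac{2CC''}{C'^2}-1=1+\frac{\kappa_1}{C-\kappa_1}+\frac{\kappa_2}{C-\kappa_2},
$$
and $(C2)$ is equivalent to (\ref{window}). The right side decreases strictly from $+\infty$ to
$-\infty$ as $C$ increases from $\min\kappa_i$ to $\max\kappa_i$. Finally $c(0)^2$ is a strictly
monotone function of $\vartheta$.
\end{pf}

\begin{remark}
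The admissible amplitudes in Theorem \ref{thm:exist} form a set of measure zero; we do not obtain a
set of positive measure. Theorem \ref{thm:non} concerns classical solutions, even in time, which
bifurcate from a linear wave. It says nothing about periodic weak solutions with cusps. The
degenerate case $c'(0)=c''(0)=0$ is not covered by either theorem.
\end{remark}

\section{Regularity}\label{sec:reg}

It remains to prove the analyticity and the convergence stated in Theorem \ref{thm:exist}. The vector
$U:=(\log A,\log B,R,S,w)$ solves a system
\be\label{U}
U_y={\rm diag}(1,-1,1,-1,0)\,U_\theta+f(U,\e)
\ee
with analytic $f$. For each $y_0$ the function $U(\cdot,y_0)$ belongs to $(\cA^2)^5$, so it is real
analytic. The Cauchy--Kovalevskaya theorem gives an analytic solution near the line $y=y_0$ with
these data. It coincides with $U$, by the uniqueness of $C^1$ solutions of (\ref{U}). Hence $U$, $t$,
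$x$, $u$ are analytic functions of $(\theta,y)$. By the inverse function theorem, $u_\e$ is analytic
on $\R\times[0,\pi]$.

As $\e\to0$ we have $\xi_\e\to\xi_*$. By Lemma \ref{lem:cauchy}, $U$ converges in
$C([0,\bar y],(\cA^2)^5)$ to the solution with $\e=0$ and datum $\xi_*$. Since $\sigma>0$, all the
$\theta$-derivatives converge uniformly, and by (\ref{U}) so do all the other derivatives. Let
$I_*$ be the odd primitive of $e^{p_*}$ and $\lambda_*:=\la e^{p_*}\ra$. In the limit,
$$
t+x=2I_*(X),\qquad t-x=2I_*(Y),\qquad u/\e=w=\eta_*(X)-\eta_*(Y).
$$
Therefore $L_\e\to2N\pi\lambda_*$ and $T_\e\to2\pi/N$. After the dilation by $\pi/L_\e$ we obtain the
asserted limit of $u_\e/\e$, with $H:=\eta_*\circ(I_*/\lambda_*)^{-1}$. This function is odd,
analytic, $2\pi$-periodic and not constant. The proof of Theorem \ref{thm:exist} is complete.

\section{Appendix}

\begin{pfn}{Lemma \ref{lem:aver}}
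The first three estimates follow from (\ref{sys}) and $K=O(\e)$. Since the solution is holomorphic in
$\e$ with uniform bounds, to prove (\ref{aver}) it is enough to compute its Taylor coefficients. Set
$$
a:=A^{1/2},\qquad b:=A^{1/2}R,\qquad\alpha:=B^{1/2},\qquad\beta:=B^{1/2}S.
$$
Then (\ref{sys}) gives
$$
a_Y=-K\alpha^2b,\qquad b_Y=-K\beta^2a,\qquad\alpha_X=-Ka^2\beta,\qquad\beta_X=-Kb^2\alpha.
$$
On $X=Y$ we have $a=\alpha=a_0:=e^{p/2}$ and $b=-\beta=b_0:=e^{p/2}r$. Note that $I'=a_0^2$,
$\eta'=a_0b_0$ and $J'=b_0^2$. Write $[f]:=f(X)-f(Y)$. Then $K=\e k_0+\e^2k_1[\eta]+O(\e^3)$ and, up to
terms $O(\e^2)$,
\begin{align*}
a&=a_0(X)+\e k_0b_0(X)[I], & b&=b_0(X)+\e k_0a_0(X)[J],\\
\alpha&=a_0(Y)+\e k_0b_0(Y)[I], & -\beta&=b_0(Y)+\e k_0a_0(Y)[J].
\end{align*}
On the line $y=N\pi$, that is $Y=X-2N\pi$, we have
$$
a=a_0(X)+\int_{X-2N\pi}^XK\alpha^2b\,dY,\qquad b=b_0(X)+\int_{X-2N\pi}^XK\beta^2a\,dY.
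$$
The terms of order $\e$ are $2N\pi k_0\la I'\ra b_0$ and $2N\pi k_0\la J'\ra a_0$. They are even in
$X$. With the notation
$$
{\cal I}(f,g)(X):=\int_{X-2N\pi}^X\big(f(X)-f(Y)\big)g'(Y)\,dY,
$$
the coefficients of $\e^2$ are
\begin{align*}
a_2&=k_1b_0\,{\cal I}(\eta,I)+2k_0^2b_0\,{\cal I}(I,\eta)+k_0^2a_0\,{\cal I}(J,I),\\
b_2&=k_1a_0\,{\cal I}(\eta,J)+2k_0^2a_0\,{\cal I}(J,\eta)+k_0^2b_0\,{\cal I}(I,J).
\end{align*}
Differentiation gives ${\cal I}(f,g)'=2N\pi\{f,g\}'$. Hence ${\cal I}(f,g)^\odd=2N\pi\{f,g\}$. Using
the antisymmetry of $\{\cdot,\cdot\}$ and (\ref{k01}), we obtain
\begin{align*}
a_2^\odd&=2N\pi\big(m_2a_0\{J,I\}-2m_1b_0\{\eta,I\}\big),\\
b_2^\odd&=2N\pi\big(-m_2b_0\{J,I\}-2m_1a_0\{\eta,J\}\big).
\end{align*}
Now $\log A=2\log a$ and $R=b/a$, and the terms of order $1$ and $\e$ in $a$, $b$ are even. Therefore
$$
\hat\xi(N\pi)^\odd=\frac{\e^2}{a_0}\Big(2a_2^\odd,\ b_2^\odd-ra_2^\odd\Big)+O(\e^3),
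$$
which is (\ref{aver}).
\end{pfn}

\begin{pfn}{Lemma \ref{lem:smooth}}
Since $\sigma>0$, the solution is smooth in $\theta$, hence also in $y$ by (\ref{sys}), and we may
differentiate the equations. From (\ref{sys}),
$$
\big(KB(R^2-S^2)\big)_X=AB\big(K'R(R^2-S^2)+2KR\rho\big),
$$
because the two terms containing $K^2$ cancel. As $A_Y=-2KABR$, it follows that
\be\label{rho}
\rho_Y=4KBR\,\rho+K'BR(R^2-S^2).
\ee
This is a linear equation for $\rho$, with coefficients bounded in $C([0,\bar y],\cA^2)$. On $y=0$ we
have $R_Y=0$, so $\rho=e^{-p}r'$, which is bounded in $\cA^2$. Hence $\rho$ is bounded in
$C([0,\bar y],\cA^2)$.

Let ${\cal P}$ be the class of polynomials in $A,B,R,S,\rho,K,K',K''$ each of whose monomials contains
one of $K,K',K''$. Every element of ${\cal P}$ is $O(\e)$ in $C([0,\bar y],\cA^2)$. The functions
$(\log A)_Y$, $R_Y$ and $\rho_Y$ belong to ${\cal P}$. The derivatives $w_X$, $B_X$, $S_X$ and
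$R_X=A\rho$ are polynomials in $A,B,R,S,\rho,K$. Therefore
$$
\big((\log A)_X\big)_Y=-2(KBR)_X\in{\cal P}.
$$
Moreover $(A^2)_Y=-4KBR\,A^2$. So, when we differentiate (\ref{rho}), the term containing $\rho_X$
cancels:
$$
(A^2\rho_X)_Y=A^2\Big(4(KBR)_X\,\rho+\big(K'BR(R^2-S^2)\big)_X\Big)\in{\cal P}.
$$
Integrating along the lines $X={\rm const}$, we find that
\be\label{incr}
\|\hat f(y)-\hat f(0)\|_2=O(\e)
\ee
for $f=\log A$, $R$, $(\log A)_X$ and $A^2\rho_X$. The differences
$(\log A)_\theta-(\log A)_X=(\log A)_Y$ and $A^2\rho_\theta-A^2\rho_X=A^2\rho_Y$ belong to
${\cal P}$. So (\ref{incr}) holds also for $f=(\log A)_\theta$ and $f=A^2\rho_\theta$. Thus
$\hat\zeta(y)-\hat\zeta(0)$ is $O(\e)$ in $\cA^3\times\cA^2=F^2$.
\end{pfn}

\begin{thebibliography}{99}

\bibitem{Ba} D. Bambusi, {\it Lyapunov center theorem for some nonlinear PDE's: a simple proof},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29, 823--837, 2000.

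\bibitem{BP} D. Bambusi, S. Paleari, {\it Families of periodic solutions of resonant PDEs},
J. Nonlinear Sci. 11, 69--87, 2001.

\bibitem{BB1} M. Berti, P. Bolle, {\it Periodic solutions of nonlinear wave equations with general
nonlinearities}, Comm. Math. Phys. 243, 315--328, 2003; arXiv:math/0211310.

\bibitem{BB2} M. Berti, P. Bolle, {\it Cantor families of periodic solutions for completely resonant
nonlinear wave equations}, Duke Math. J. 134, 359--419, 2006.

\bibitem{BFPT} M. Berti, R. Feola, M. Procesi, S. Terracina, {\it Reducibility of Klein--Gordon
equations with maximal order perturbations}, arXiv:2402.11377.

\bibitem{BZ} A. Bressan, Y. Zheng, {\it Conservative solutions to a nonlinear variational wave
equation}, Comm. Math. Phys. 266, 471--497, 2006.

\bibitem{CW} W. Craig, C. E. Wayne, {\it Newton's method and periodic solutions of nonlinear wave
equations}, Comm. Pure Appl. Math. 46, 1409--1498, 1993.

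\bibitem{FM} F. Ficek, M. Maliborski, {\it New class of time-periodic solutions to the 1D cubic wave
equation}, arXiv:2506.10839.

\bibitem{GG} S. T. Galtung, K. Grunert, {\it Wave breaking for the nonlinear variational wave
equation}, arXiv:2502.19889.

\bibitem{GMP} G. Gentile, V. Mastropietro, M. Procesi, {\it Periodic solutions for completely resonant
nonlinear wave equations with Dirichlet boundary conditions}, Comm. Math. Phys. 256, 437--490, 2005.

\bibitem{GHZ} R. T. Glassey, J. K. Hunter, Y. Zheng, {\it Singularities of a variational wave
equation}, J. Differential Equations 129, 49--78, 1996.

\bibitem{Gr} J. M. Greenberg, {\it Smooth and time-periodic solutions to the quasilinear wave
equation}, Arch. Rational Mech. Anal. 60, 29--50, 1975.

\bibitem{GR} K. Grunert, A. Reigstad, {\it Traveling waves for the nonlinear variational wave
equation}, arXiv:2009.03178.

\bibitem{He} M. R. Herman, {\it Simple proofs of local conjugacy theorems for diffeomorphisms of the
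circle with almost every rotation number}, Bol. Soc. Brasil. Mat. 16, 45--83, 1985.

\bibitem{HR} H. Holden, X. Raynaud, {\it Global semigroup of conservative solutions of the nonlinear
variational wave equation}, Arch. Ration. Mech. Anal. 201, 871--964, 2011.

\bibitem{HS} J. K. Hunter, R. Saxton, {\it Dynamics of director fields}, SIAM J. Appl. Math. 51,
1498--1521, 1991.

\bibitem{IPT} G. Iooss, P. I. Plotnikov, J. F. Toland, {\it Standing waves on an infinitely deep
perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177, 367--478, 2005.

\bibitem{KT} J. B. Keller, L. Ting, {\it Periodic vibrations of systems governed by nonlinear partial
differential equations}, Comm. Pure Appl. Math. 19, 371--420, 1966.

\bibitem{KM} S. Klainerman, A. Majda, {\it Formation of singularities for wave equations including the
nonlinear vibrating string}, Comm. Pure Appl. Math. 33, 241--263, 1980.

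\bibitem{La} P. D. Lax, {\it Development of singularities of solutions of nonlinear hyperbolic partial
differential equations}, J. Math. Phys. 5, 611--613, 1964.

\bibitem{LS} B. V. Lidskii, E. I. Shulman, {\it Periodic solutions of the equation
$u_{tt}-u_{xx}+u^3=0$}, Funct. Anal. Appl. 22, 332--333, 1988.

\bibitem{QKG} {\it Quasi periodic standing waves for reversible quasilinear Klein Gordon equations},
preprint, arXiv:2612.42859.

\bibitem{Ra} P. H. Rabinowitz, {\it Free vibrations for a semilinear wave equation},
Comm. Pure Appl. Math. 31, 31--68, 1978.

\bibitem{TY} B. Temple, R. Young, {\it The nonlinear theory of sound}, arXiv:2305.15623.

\bibitem{ZZ} P. Zhang, Y. Zheng, {\it Rarefactive solutions to a nonlinear variational wave equation of
liquid crystals}, Comm. Partial Differential Equations 26, 381--419, 2001.

\end{thebibliography}
\end{document}
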